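\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Th}{\mathcal{T}_h}
\newcommand{\Ch}{\mathcal{C}_h}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\divG}{\operatorname{div}_\Gamma}
\newcommand{\norm}[1]{\|#1\|}

\title{Discontinuous Galerkin methods for conservation laws on surfaces:\\ the optimal rate for discontinuous solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study nonlinear scalar conservation laws on closed surfaces, with data of bounded variation, on arbitrary shape-regular meshes. We prove that monotone finite volume schemes, which are the discontinuous Galerkin methods of lowest degree, converge in $L^1$ with the optimal order $h^{1/2}$. This improves the classical order $h^{1/4}$, also for flat domains in any dimension. The same order holds for semi-discrete, slope-limited discontinuous Galerkin methods of any degree $k$, which retain the order $h^{k+1/2}$ for smooth solutions.
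\end{abstract}

\section{Introduction}

Many transport processes take place on curved surfaces, from surfactants on a fluid interface to geophysical flows on the sphere. When transport dominates and is nonlinear, smooth data develop steep fronts, and in the limit of vanishing diffusion they develop shocks.

Finite elements on surfaces go back to \cite{Dz}, and their high order version was analysed in \cite{De}. Discontinuous Galerkin (DG) methods for elliptic problems on surfaces were introduced in \cite{DMS} and given a unified high order analysis in \cite{ADMSSV}. A main motivation of \cite{ADMSSV} is the ability of DG methods to cope with steep gradients and discontinuities. Its error estimates, however, require a solution in $H^{k+1}$. It is natural to ask how fast DG methods converge when the solution does jump.

For nonlinear conservation laws on unstructured meshes this question has been open even in the plane and for degree $k=0$, where the method is a monotone finite volume scheme. On uniform Cartesian grids and for data of bounded variation, Kuznetsov \cite{Ku} proved the order $h^{1/2}$ in $L^1$, which cannot be improved \cite{TT,Sa}. On unstructured meshes no uniform bound on the total variation of the discrete solution is available, and the same argument gives only $h^{1/4}$ \cite{CCL,Vi,EGGH,CH}. The order $h^{1/4}$ was extended to shock-capturing DG methods in \cite{CG} and to finite volumes on manifolds in \cite{LON,Gi}. The error due to approximating the surface was estimated in \cite{GM}. The order $h^{1/2}$ is known for grids with special structure \cite{CGY} and for linear transport \cite{Des,MV,DL}. To our knowledge, $h^{1/4}$ has remained the best bound for general nonlinear fluxes and general meshes.

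In this paper we close this gap. We prove the order $h^{1/2}$ for every monotone Lipschitz numerical flux, on every shape-regular triangulation of a closed manifold of any dimension, with no convexity assumption on the flux. The result covers explicit time stepping and polyhedral approximations of the surface. It extends to DG methods of any degree $k\ge1$ with a Lax--Friedrichs flux and a bound on the oscillation within each element. For $k\ge1$ we treat the semi-discrete method on the exact surface, and we make no claim about DG methods without a limiter.

The proof never estimates the total variation of the discrete solution. We use the doubling of variables of Kruzhkov and Kuznetsov \cite{Kr,Ku}, but we do not compare the discrete solution with the exact one. We compare it with the solution of an auxiliary equation that carries a nonlocal viscosity, acting over a distance that is a large multiple of $h$. An elementary inequality between four real numbers then shows that the leading consistency error is dominated by the sum of two entropy dissipations, that of the scheme and that of the auxiliary equation. Retaining the dissipation of both solutions is a device from the uniqueness theory of degenerate parabolic and nonlocal equations \cite{Ca,CP,CJ}. What is new here is to introduce an artificial dissipation for the purpose of absorbing the irregularity of the mesh.

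Section 2 states the model problem and Section 3 defines the methods. Section 4 collects the technical tools, including the auxiliary equation. The error estimates are stated and proved in Section 5.

\section{Model problem}

Let $\Gamma\subset\R^N$ be a smooth, compact, connected submanifold of dimension $d\ge1$ without boundary. The main examples are closed surfaces in $\R^3$ and flat tori, the latter corresponding to periodic problems in $\R^d$. We write $\nabla_\Gamma$, $\divG$ and $\Delta_\Gamma$ for the tangential operators, $(\cdot,\cdot)$ for the inner product of $L^2(\Gamma)$, and $|z|_{BV}$ for the total variation of $z$.

Let $F:\Gamma\times\R\to\R^N$ be smooth and satisfy
\begin{equation}\label{eq:F}
F(x,\xi)\in T_x\Gamma,\qquad \divG F(\cdot,\xi)=0\qquad\text{for all }\xi\in\R .
\end{equation}
Given $u_0\in L^\infty(\Gamma)$ and $T>0$, we consider the problem
\begin{equation}\label{eq:pde}
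\partial_tu+\divG\big(F(x,u)\big)=0\quad\text{on }\Gamma\times(0,T),\qquad u(0)=u_0 .
\end{equation}
The Kruzhkov entropy flux is
\[
q(x,a,\xi)=\sgn(a-\xi)\big(F(x,a)-F(x,\xi)\big).
\]
It is symmetric in $a$ and $\xi$, and divergence free in $x$. A bounded function $u\in C([0,T];L^1(\Gamma))$ with $u(0)=u_0$ is an \emph{entropy solution} if
\begin{equation}\label{eq:entropy}
\int_\Gamma|u(t_2)-\xi|\,\varphi-\int_\Gamma|u(t_1)-\xi|\,\varphi\le\int_{t_1}^{t_2}\!\!\int_\Gamma q(x,u,\xi)\cdot\nabla_\Gamma\varphi
\end{equation}
for all $\xi\in\R$, all $t_1<t_2$ and all smooth $\varphi\ge0$. There is exactly one entropy solution, and $\norm{u(t)}_{L^\infty}\le\norm{u_0}_{L^\infty}$ \cite{BL}. We may therefore multiply $F$ by a cut-off function of $\xi$, and we assume from now on that $F$ vanishes for large $|\xi|$.

The notation $a\lesssim b$ means $a\le Cb$. Unless stated otherwise, $C$ depends only on $\Gamma$, $F$, $T$, the degree $k$, the shape regularity of the mesh and the constants in \eqref{eq:H3} and \eqref{eq:geo} below. We write $a\sim b$ if $a\lesssim b\lesssim a$, and $O(b)$ for a quantity whose modulus is $\lesssim b$.

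\section{High order DG approximation}

Let $\Th$ be a conforming triangulation of $\Gamma$ by curved simplices $K=G_K(\widehat K)$, where $\widehat K$ is the reference simplex. Let $h_K$ be the diameter of $K$ and $h=\max_Kh_K$. Shape regularity means that neighbouring elements have comparable diameters, that $|DG_K\,\beta|\gtrsim h_K|\beta|$ for all $\beta\in\R^d$, and that $|D^jG_K|\lesssim h_K^j$ for $1\le j\le\max(2,k+1)$. The lifted triangulations of \cite{Dz} have these properties. We do not assume quasi-uniformity.

For a face $e$ of $K$, we denote by $K'$ the element on the other side and by $n_K$ the outer unit conormal. The symbol $\sum_{K,e}$ stands for the sum over all elements $K$ and all their faces $e$. Shape regularity gives
\begin{equation}\label{eq:mesh}
h_K|e|\sim|K|\sim|K'|,\qquad |n_K(x)-n_K(x')|\lesssim h_K\quad\text{for }x,x'\in e .
\end{equation}
The DG space of degree $k\ge0$ is
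\[
S_{hk}=\{z\in L^2(\Gamma):z\circ G_K\in\mathbb P^k(\widehat K)\ \ \forall K\in\Th\}.
\]
We write $\bar z_K$ for the mean of $z$ over $K$, and $\bar z$ for the piecewise constant function with these values.

\subsection{Formulation}

The numerical fluxes $\widehat H_{K,e}(x,a,b)$, $x\in e$, are assumed to be conservative, consistent and monotone:
\begin{align}
&\widehat H_{K,e}(x,a,b)=-\widehat H_{K',e}(x,b,a),\label{eq:H1}\\
&\widehat H_{K,e}(x,a,a)=F(x,a)\cdot n_K(x),\label{eq:H2}\\
&\gamma(a-a')\le\widehat H_{K,e}(x,a,b)-\widehat H_{K,e}(x,a',b)\le L(a-a')\quad\text{for }a\ge a'.\label{eq:H3}
\end{align}
Here $L>0$ and $\gamma\ge0$, and we require $\gamma>0$ only if $k\ge1$. By \eqref{eq:H1}, the flux is nonincreasing in $b$, with the same constants. We denote by $H_{K,e}(a,b)$ the mean of $\widehat H_{K,e}(\cdot,a,b)$ over $e$. For $k=0$ only this mean enters, and \eqref{eq:H2} is needed only in the mean. By \eqref{eq:F},
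\begin{equation}\label{eq:const}
\sum_{e\subset\partial K}|e|\,H_{K,e}(\xi,\xi)=0\qquad\text{for all }\xi\in\R .
\end{equation}

For piecewise smooth $z$ and $\chi$ we set
\[
\mathcal B(z;\chi)=-\sum_K\int_KF(x,z)\cdot\nabla_\Gamma\chi+\sum_{K,e}\int_e\widehat H_{K,e}(x,z|_K,z|_{K'})\,\chi|_K .
\]
The limiter is the constraint that the solution lie in the closed convex set
\[
\Ch=\{z\in S_{hk}:|z-\bar z_K|\le Mh_K\text{ on }K,\ \ \forall K\in\Th\}.
\]
Here $M>0$ is a parameter if $k\ge1$. If $k=0$ we put $M=0$, and $\Ch=S_{h0}$. The method reads: find a Lipschitz function $u_h:[0,T]\to\Ch$ such that $u_h(0)$ is the $L^2$ projection of $u_0$ onto $\Ch$ and, for almost every $t$,
\begin{equation}\label{eq:dg}
(\partial_tu_h,z-u_h)+\mathcal B(u_h;z-u_h)\ge0\qquad\forall z\in\Ch .
\end{equation}
This is the time-continuous form of projecting onto $\Ch$ after each time step. It is the usual DG method as long as the constraint is inactive. Since $z\mapsto\mathcal B(z;\cdot)$ is Lipschitz, \eqref{eq:dg} has a unique solution \cite[Chapter III]{Br}.

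The set $\Ch$ is invariant under the addition of piecewise constants. Testing with these, we find that $w=\bar u_h$ satisfies $w(0)=\bar u_0$ and
\begin{equation}\label{eq:means}
|K|\,\frac{dw_K}{dt}+\sum_{e\subset\partial K}|e|\big(H_{K,e}(w_K,w_{K'})+r_{K,e}\big)=0,
\end{equation}
where, by \eqref{eq:H1} and \eqref{eq:H3},
\begin{equation}\label{eq:r}
r_{K,e}=-r_{K',e},\qquad|r_{K,e}|\lesssim Mh_K .
\end{equation}
For $k=0$ we have $r_{K,e}=0$, and \eqref{eq:means} is the monotone finite volume scheme.

\subsection{Examples of numerical fluxes}

The Godunov and Engquist--Osher fluxes satisfy \eqref{eq:H1}--\eqref{eq:H3} with $\gamma=0$. The Lax--Friedrichs flux
\[
\widehat H_{K,e}(x,a,b)=\tfrac12\big(F(x,a)+F(x,b)\big)\cdot n_K+\tfrac\alpha2(a-b),\qquad\alpha>\sup|\partial_\xi F|,
\]
satisfies them with $\gamma>0$.

\subsection{The explicit scheme on an approximate surface}

For $k=0$ we also consider the fully discrete scheme
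\begin{equation}\label{eq:explicit}
U_K^{n+1}=U_K^n-\frac{\tau}{|K|_h}\sum_{e\subset\partial K}\widetilde H_{K,e}(U_K^n,U_{K'}^n),\qquad U^0=\bar u_0 .
\end{equation}
The time step satisfies the CFL condition $\tau L|\partial K|\le|K|$ for all $K$. The approximate areas and fluxes satisfy
\begin{equation}\label{eq:geo}
\big||K|_h-|K|\big|\lesssim h_K^2|K|,\qquad\big|\widetilde H_{K,e}(a,b)-|e|H_{K,e}(a,b)\big|\lesssim h_K^2|e|\,(1+|a|+|b|).
\end{equation}
The classical scheme has $|K|_h=|K|$ and $\widetilde H_{K,e}=|e|H_{K,e}$.

As a second example, let $\Th$ be the lift of a polyhedral surface $\Gamma_h\subset\R^3$ with vertices on $\Gamma$, and take areas and lengths from $\Gamma_h$. Evaluate the Lax--Friedrichs flux at the lifted edge midpoint, with $n_K$ replaced by $\frac12(n_h^+-n_h^-)$, where $n_h^\pm$ are the conormals of the two flat triangles. Then \eqref{eq:geo} follows from the midpoint rule and the elementwise second order estimates for areas, lengths and projected conormals in \cite[Lemma 4.1]{ADMSSV}.

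\section{Technical tools}

This section provides a kernel for the doubling of variables, the inequality for the numerical flux on which the argument rests, and the auxiliary equation.

\subsection{Geometric estimates}

Assume $h\le1$, and set
\[
\eps=h^{1/2},\qquad\rho(z)=\eps^2(\eps^2+|z|^2)^{-(d+2)/2},\quad z\in\R^N .
\]
We denote by $\nabla\rho$ the gradient in $\R^N$. The regularity of the data is measured by
\[
\omega_\eps(u_0)=\int_\Gamma\int_\Gamma|u_0(x)-u_0(y)|\,\rho(x-y)\,dy\,dx,
\]
which is an $L^1$ modulus of continuity at the scale $\eps$.

\begin{lemma}\label{lem:geo}
\begin{enumerate}
\item[(a)] We have $|D^j\rho(z)|\lesssim(\eps+|z|)^{-j}\rho(z)$ for $j=1,2$, and $\rho(z+z')\sim\rho(z)$ for $|z'|\lesssim\eps$. Moreover, $\int_\Gamma\rho(x-y)\,dy\sim1$ for $x\in\Gamma$.
\item[(b)] We have $\omega_\eps(z)\lesssim\eps|z|_{BV}$.
\item[(c)] There are smooth, divergence free, tangent fields $X_1,\dots,X_p$, depending only on $\Gamma$, such that every $\beta\in T_x\Gamma$ can be written as $\sum_i\beta_iX_i(x)$ with $|\beta_i|\lesssim|\beta|$.
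\item[(d)] Let $h\le\ell\le\eps$, and let $\Phi_i$ be the flow of $X_i$ at time $\ell$. Then $\Phi_i$ preserves the measure of $\Gamma$. For $x,y\in\Gamma$ we have $\rho(x-\Phi_i^{\pm1}y)\sim\rho(x-y)$ and
\begin{equation}\label{eq:flow}
\rho(x-\Phi_i^{\mp1}y)-\rho(x-y)=\pm\ell\,X_i(x)\cdot\nabla\rho(x-y)+O(\ell^2/h)\,\rho(x-y),
\end{equation}
with constants independent of $\ell$.
\end{enumerate}
\end{lemma}

The proof is given in Appendix A. On a flat torus the $\Phi_i$ can be taken to be translations.

\subsection{Dissipation of the numerical flux}

Fix $K$, $e$ and $a,b\in\R$, and write $H=H_{K,e}$. With $\vee=\max$ and $\wedge=\min$, the numerical entropy flux of \cite{CM} is
\[
Q(a,b,\xi)=H(a\vee\xi,b\vee\xi)-H(a\wedge\xi,b\wedge\xi).
\]
Note that $Q(a,a,\xi)$ is the mean of $q(\cdot,a,\xi)\cdot n_K$ over $e$. We define the dissipation and the consistency error at level $\xi$ by
\begin{align}
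m(\xi)&=\sgn(a-\xi)\big(H(a,b)-H(\xi,\xi)\big)-Q(a,b,\xi),\label{eq:m}\\
R(\xi)&=Q(a,b,\xi)-Q(a,a,\xi).\notag
\end{align}

\begin{lemma}\label{lem:four}
Let $\xi,\xi'\ne a$. Then $m(\xi)\ge0$, and $m(\xi)\ge2\gamma|b-\xi|$ if $\xi$ lies between $a$ and $b$. Moreover, $|R(\xi)|\le L|a-b|$ and
\begin{equation}\label{eq:four}
|R(\xi)-R(\xi')|\le m(\xi)+m(\xi')+2L\,|\xi-\xi'|\,\big|\sgn(a-\xi)-\sgn(a-\xi')\big| .
\end{equation}
\end{lemma}

\begin{proof}
By monotonicity, for $\xi>a$,
\[
m(\xi)=\big[H(\xi,\xi)-H(\xi,b\vee\xi)\big]+\big[H(a,b\wedge\xi)-H(a,b)\big]\ge2\gamma(b-\xi)_+ ,
\]
and for $\xi<a$,
\[
m(\xi)=\big[H(a,b)-H(a,b\vee\xi)\big]+\big[H(\xi,b\wedge\xi)-H(\xi,\xi)\big]\ge2\gamma(\xi-b)_+ .
\]
The identity $|s\vee t-s'\vee t|+|s\wedge t-s'\wedge t|=|s-s'|$ shows that $|R|\le L|a-b|$ and that $R$ is Lipschitz in $\xi$ with constant $4L$. The latter gives \eqref{eq:four} when $\xi$ and $\xi'$ lie on opposite sides of $a$. Since $Q(a,a,\xi)=\sgn(a-\xi)(H(a,a)-H(\xi,\xi))$, we also have
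\[
R(\xi)=\sgn(a-\xi)\big(H(a,b)-H(a,a)\big)-m(\xi).
\]
If $\xi$ and $\xi'$ lie on the same side of $a$, it follows that $|R(\xi)-R(\xi')|=|m(\xi)-m(\xi')|\le m(\xi)+m(\xi')$.
\end{proof}

\subsection{The auxiliary equation}

Let $h\le\ell\le\eps$ and $\kappa>0$. For smooth initial data $v_0$, let $v$ solve
\begin{equation}\label{eq:aux}
\partial_tv+\divG\big(F(y,v)\big)=h\Delta_\Gamma v+\kappa\sum_{i=1}^p\big(v\circ\Phi_i+v\circ\Phi_i^{-1}-2v\big),\qquad v(0)=v_0 .
\end{equation}
This is a semilinear, uniformly parabolic equation. Its flux has bounded derivatives, and its nonlocal term is a bounded linear operator on every Sobolev space. It therefore has a unique smooth global solution. The term $h\Delta_\Gamma v$ serves only to make $v$ smooth, and we need no quantitative bound on $v$.

Fix $0<\delta\le\eps$. On $Y=\Gamma\times(-\delta,\delta)$ we use the measure $d\mu=(2\delta)^{-1}dy\,d\sigma$ and the functions
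\[
V(y,\sigma)=v(y)+\sigma,\qquad V_i(y,\sigma)=v(\Phi_iy)+\sigma .
\]
The shift by $\sigma$ makes all level sets of $V$ and $V_i$ null sets. For bounded functions $z$ and $v$ on $\Gamma$ we define
\begin{align*}
\cI(z,v)&=\int_\Gamma\int_Y|z(x)-V|\,\rho(x-y)\,d\mu\,dx,\\
\cJ(z,v)&=\int_\Gamma\int_Yq(x,z(x),V)\cdot\nabla\rho(x-y)\,d\mu\,dx,\\
\cN(z,v)&=\sum_{i=1}^p\int_\Gamma\int_Y|V_i-V|\,\big|\sgn(z(x)-V_i)-\sgn(z(x)-V)\big|\,\rho(x-y)\,d\mu\,dx .
\end{align*}
The functional $\cI$ is a distance between $z$ and $v$, and $\cJ$ is the transport term. The functional $\cN$ is the nonlocal dissipation of $v$ at the levels taken by $z$. Note that
\[
\cI(z,v)=\int_\Gamma\int_\Gamma\eta\big(v(y)-z(x)\big)\rho(x-y)\,dy\,dx,\qquad\eta(s)=\frac1{2\delta}\int_{-\delta}^\delta|s+\sigma|\,d\sigma,
\]
and that $\eta$ is convex with Lipschitz derivative.

\begin{lemma}\label{lem:aux}
There are $c_0,C>0$, independent of $h$, $\ell$, $\kappa$, $\delta$ and $v_0$, such that for every fixed $z\in L^\infty(\Gamma)$ the solution of \eqref{eq:aux} satisfies
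\[
\frac d{dt}\cI(z,v(t))\le-\cJ(z,v)-c_0\kappa\,\cN(z,v)+C\Big(1+\frac{\kappa\ell^2}h\Big)\cI(z,v).
\]
\end{lemma}

\begin{proof}
Fix $x$ and put $a=z(x)$. We multiply \eqref{eq:aux} by $\eta'(v-a)\rho(x-y)$ and integrate in $y$.

We begin with the transport term. By \eqref{eq:F},
\[
\eta'(v-a)\divG\big(F(y,v)\big)=\divG\Big(\frac1{2\delta}\int_{-\delta}^\delta q(y,v,a-\sigma)\,d\sigma\Big).
\]
After an integration by parts, its contribution to the time derivative is
\[
-\int_Yq(y,V-\sigma,a-\sigma)\cdot\nabla\rho(x-y)\,d\mu .
\]
Since $\partial_\xi F$ is Lipschitz,
\[
|q(y,V-\sigma,a-\sigma)-q(x,a,V)|\lesssim(|x-y|+\delta)\,|a-V|,
\]
while $(|x-y|+\delta)|\nabla\rho|\lesssim\rho$ by Lemma \ref{lem:geo}(a). After integration in $x$ we obtain $-\cJ+O(\cI)$.

For the viscous term we use $\eta'(v-a)\Delta_\Gamma v\le\Delta_\Gamma\eta(v-a)$ and $h|\Delta_{\Gamma,y}\rho(x-y)|\lesssim\rho(x-y)$. Its contribution is at most $C\cI$.

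For the nonlocal term we write
\[
\eta'(s-a)(s'-s)=\eta(s'-a)-\eta(s-a)-B(s',s),
\]
where $B\ge0$ by convexity. Since $\Phi_i$ preserves the measure, the terms in $\eta$ contribute, for each $i$,
\[
\kappa\int_\Gamma\eta(v-a)\big[\rho(x-\Phi_iy)+\rho(x-\Phi_i^{-1}y)-2\rho(x-y)\big]dy .
\]
By \eqref{eq:flow}, the integral of this in $x$ is $O(\kappa\ell^2/h)\,\cI$. With $v_i=v\circ\Phi_i$, the terms in $B$ contribute
\begin{align*}
&-\kappa\int_\Gamma\big[B(v_i,v)\rho(x-y)+B(v,v_i)\rho(x-\Phi_iy)\big]dy\\
&\qquad\le-c_0\kappa\int_\Gamma\big[B(v_i,v)+B(v,v_i)\big]\rho(x-y)\,dy .
\end{align*}
Finally,
\begin{align*}
B(v_i,v)+B(v,v_i)&=\big(\eta'(v_i-a)-\eta'(v-a)\big)(v_i-v)\\
&=\frac1{2\delta}\int_{-\delta}^\delta|V_i-V|\,\big|\sgn(a-V_i)-\sgn(a-V)\big|\,d\sigma .
\end{align*}
Summing over $i$ and integrating in $x$ gives $-c_0\kappa\cN$.
\end{proof}

\section{Convergence}

Our main result is the following.

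\begin{theorem}\label{thm:main}
Let $k\ge0$ and $u_0\in L^\infty(\Gamma)$. Let $u$ be the entropy solution of \eqref{eq:pde} and $u_h$ the solution of \eqref{eq:dg}. Then, for $h$ small enough,
\[
\max_{0\le t\le T}\norm{u(t)-u_h(t)}_{L^1(\Gamma)}\lesssim\omega_{\sqrt h}(u_0)+(M+M^2)\,h^{1/2}.
\]
In particular, if $u_0$ has bounded variation, then
\[
\max_{0\le t\le T}\norm{u(t)-u_h(t)}_{L^1(\Gamma)}\lesssim h^{1/2}\big(|u_0|_{BV}+M+M^2\big).
\]
Recall that $M=0$ for the finite volume scheme.
\end{theorem}

The same order holds for the explicit scheme.

\begin{theorem}\label{thm:explicit}
Let $u_0\in L^\infty(\Gamma)$ have bounded variation, and assume the CFL condition and \eqref{eq:geo}. Then, for $h$ small enough, the solution of \eqref{eq:explicit} satisfies
\[
\max_{n\tau\le T}\norm{u(n\tau)-U^n}_{L^1(\Gamma)}\lesssim h^{1/2}|u_0|_{BV}+h\big(1+\norm{u_0}_{L^\infty}\big).
\]
\end{theorem}

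The exponent $1/2$ cannot be improved, even on uniform grids in one dimension \cite{TT,Sa}. Our last result shows that the limiter does not spoil the accuracy for smooth solutions.

\begin{theorem}\label{thm:smooth}
Let $k\ge1$ and $u\in C^1(\Gamma\times[0,T])\cap L^\infty(0,T;H^{k+1}(\Gamma))$. There is $C_\Pi$, depending only on $k$, $\Gamma$ and the shape regularity, such that for $M\ge C_\Pi\norm{\nabla_\Gamma u}_{L^\infty}$,
\[
\max_{0\le t\le T}\norm{u(t)-u_h(t)}_{L^2(\Gamma)}\le C(u,M)\,h^{k+1/2}.
\]
\end{theorem}

To prove Theorem \ref{thm:main} we show that both $w=\bar u_h$ and $u$ stay close to $v$ in the distance $\cI$. The main step is the following counterpart of Lemma \ref{lem:aux} for the scheme.

\begin{lemma}\label{lem:scheme}
There are $\Lambda\ge1$ and $C_1,C>0$, independent of $h$, $\ell$, $\delta$ and $M$, with the following property. If $\Lambda h\le\ell\le\eps$, then at every time at which \eqref{eq:means} holds, and for every fixed $v\in L^\infty(\Gamma)$,
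\[
\frac d{dt}\cI(w(t),v)\le\cJ(w,v)+\frac{C_1}\ell\,\cN(w,v)+C\,\frac\ell h\,\cI(w,v)+C\Big(Mh^{1/2}+\frac{M^2h}\delta\Big).
\]
\end{lemma}

\begin{proof}
For $y\in\Gamma$ let $\varphi=\rho(\cdot-y)$, and let $\varphi_K$ and $\varphi_e$ be its means over $K$ and $e$. By Lemma \ref{lem:geo}(a), all values of $\varphi$ on $K\cup K'$ are comparable to $\varphi_K$, and they differ from it by $O(h_K/\eps)\varphi_K$. We denote by $Q_{K,e}$, $m_{K,e}$ and $R_{K,e}$ the functions of $\xi$ from Section 4.2 with $a=w_K$ and $b=w_{K'}$, and we put $s_K(\xi)=\sgn(w_K-\xi)$. The dissipation of the scheme is
\[
\cD=\sum_{K,e}|e|\int_Ym_{K,e}(V)\,\varphi_K\,d\mu\ge0 .
\]

\emph{Step 1: the entropy balance.} Let $\xi$ differ from all the values $w_K$. By \eqref{eq:means}, \eqref{eq:const} and \eqref{eq:m},
\[
\sum_K|K|\,\varphi_Ks_K\frac{dw_K}{dt}=-\sum_{K,e}|e|\,\varphi_K\big(Q_{K,e}+m_{K,e}+s_Kr_{K,e}\big).
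\]
Since $Q_{K,e}=-Q_{K',e}$, we have
\[
-\sum_{K,e}|e|\,\varphi_KQ_{K,e}=\sum_{K,e}|e|\,(\varphi_e-\varphi_K)Q_{K,e}.
\]
On the other hand, $q(\cdot,w_K,\xi)$ is divergence free, so that
\[
\int_\Gamma q(x,w,\xi)\cdot\nabla_\Gamma\varphi=\sum_{K,e}\int_eq(x,w_K,\xi)\cdot n_K\,(\varphi-\varphi_K).
\]
By \eqref{eq:mesh}, $q(x,w_K,\xi)\cdot n_K$ differs from its mean over $e$ by $O(h_K|w_K-\xi|)$. Replacing it by this mean changes the last sum by $O(\sum_K|K|\,|w_K-\xi|\varphi_K)$. We now take $\xi=V$ and integrate over $Y$. This gives
\begin{equation}\label{eq:balance}
\frac d{dt}\cI=\cJ-\cD+T_1+T_2+O(\cI),
\end{equation}
where
\[
T_1=\sum_{K,e}|e|\int_YR_{K,e}(V)(\varphi_e-\varphi_K)\,d\mu,\qquad T_2=-\sum_{K,e}|e|\,r_{K,e}\int_Ys_K(V)\,\varphi_K\,d\mu .
\]

\emph{Step 2: moving the difference from the mesh to $v$.} Fix a point $x_K\in K$. For $x\in K$, the vector $x-x_K$ is tangent to $\Gamma$ at $x_K$ up to $O(h_K^2)$. Since $h_K^2/\eps^2\le h_K$, Taylor's formula gives
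\[
\varphi_e-\varphi_K=\beta\cdot\nabla\rho(x_K-y)+O(h_K)\,\varphi_K,
\]
where $\beta\in T_{x_K}\Gamma$ depends on $K$ and $e$ but not on $y$, and $|\beta|\lesssim h_K$. Write $\beta=\sum_i\beta_iX_i(x_K)$ with $|\beta_i|\lesssim h_K$. Then \eqref{eq:flow} yields
\[
\varphi_e-\varphi_K=\sum_i\frac{\beta_i}\ell\big[\rho(x_K-\Phi_i^{-1}y)-\rho(x_K-y)\big]+O\Big(\frac{h_K\ell}h\Big)\varphi_K .
\]
By Lemma \ref{lem:four}, $|R_{K,e}(V)|\le L(|w_K-V|+|w_{K'}-V|)$. In view of \eqref{eq:mesh} and $\varphi_K\sim\varphi_{K'}$, the remainder contributes $O(\ell/h)\,\cI$ to $T_1$. In the other terms we substitute $\Phi_iy$ for $y$, which gives
\[
\int_YR_{K,e}(V)\big[\rho(x_K-\Phi_i^{-1}y)-\rho(x_K-y)\big]d\mu=\int_Y\big[R_{K,e}(V_i)-R_{K,e}(V)\big]\rho(x_K-y)\,d\mu .
\]
Hence
\begin{equation}\label{eq:T1}
|T_1|\lesssim\frac\ell h\,\cI+\sum_i\sum_{K,e}\frac{|e|h_K}\ell\int_Y\big|R_{K,e}(V_i)-R_{K,e}(V)\big|\,\varphi_K\,d\mu .
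\end{equation}

\emph{Step 3: absorption.} We apply \eqref{eq:four} with $\xi=V_i$ and $\xi'=V$. By a change of variables and Lemma \ref{lem:geo}(d),
\[
\int_Ym_{K,e}(V_i)\,\varphi_K\,d\mu\lesssim\int_Ym_{K,e}(V)\,\varphi_K\,d\mu .
\]
The first two terms of \eqref{eq:four} therefore contribute $O(h/\ell)\,\cD$ to \eqref{eq:T1}. Since $|e|h_K\varphi_K\lesssim\int_K\rho(x-y)\,dx$, the third term contributes $O(1/\ell)\,\cN$. None of these constants depends on $\ell$. Thus, if $\Lambda$ is large enough and $\ell\ge\Lambda h$,
\begin{equation}\label{eq:T1b}
|T_1|\le\frac12\cD+\frac{C_1}\ell\,\cN+C\,\frac\ell h\,\cI .
\end{equation}
For $k=0$ we have $T_2=0$, and the proof is complete.

\emph{Step 4: the high order term.} Let $k\ge1$, so that $\gamma>0$. By \eqref{eq:r}, each face $e=K\cap K'$ contributes to $T_2$ the amount
\[
-|e|\,r_{K,e}\int_Y\big[(s_K-s_{K'})\varphi_K+s_{K'}(\varphi_K-\varphi_{K'})\big]d\mu .
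\]
Since $\int_\Gamma\varphi_K\,dy\lesssim1$, the terms with $\varphi_K-\varphi_{K'}$ add up to at most
\[
C\sum_{K,e}|e|\,Mh_K^2/\eps\lesssim Mh^{1/2}.
\]
For the terms with $s_K-s_{K'}$, Lemma \ref{lem:four} gives
\[
m_{K,e}+m_{K',e}\ge\gamma\,|w_K-w_{K'}|\,|s_K-s_{K'}| .
\]
If $C_*$ is a large enough constant, the faces with $|w_K-w_{K'}|\ge C_*Mh_K$ therefore contribute at most $\cD/2$. On the remaining faces,
\[
\frac1{2\delta}\int_{-\delta}^\delta|s_K(V)-s_{K'}(V)|\,d\sigma\le\frac{|w_K-w_{K'}|}\delta\le\frac{C_*Mh_K}\delta,
\]
and their contribution is at most $C\sum_{K,e}|e|M^2h_K^2/\delta\lesssim M^2h/\delta$. Inserting these bounds and \eqref{eq:T1b} into \eqref{eq:balance} proves the lemma.
\end{proof}

We now fix the parameters of the auxiliary equation as
\begin{equation}\label{eq:choice}
\ell=\Lambda h,\qquad\kappa=\frac{C_1}{c_0\ell},
\end{equation}
and assume $h\le\Lambda^{-2}$, so that $\ell\le\eps$. Both $\ell/h$ and $\kappa\ell^2/h$ are then fixed constants.

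\begin{lemma}\label{lem:exact}
With the choice \eqref{eq:choice}, we have $\cI(u(t),v(t))\lesssim\cI(u_0,v_0)$ for $0\le t\le T$.
\end{lemma}

\begin{proof}
Let $0=t_0<\dots<t_n=t$. On $(t_j,t_{j+1})$ we first use \eqref{eq:entropy} with $\xi=v(y,t_j)+\sigma$ and $\varphi=\rho(\cdot-y)$, and integrate over $Y$. We then use Lemma \ref{lem:aux} with $z=u(t_{j+1})$ and discard $\cN$. This gives
\begin{multline*}
\cI(u(t_{j+1}),v(t_{j+1}))-\cI(u(t_j),v(t_j))\\
\le\int_{t_j}^{t_{j+1}}\big[\cJ(u(s),v(t_j))-\cJ(u(t_{j+1}),v(s))+C\,\cI(u(t_{j+1}),v(s))\big]ds .
\end{multline*}
For fixed $h$, the functionals $\cI$ and $\cJ$ are Lipschitz in $L^1(\Gamma)$ in both arguments, and $u,v\in C([0,T];L^1(\Gamma))$. We sum over $j$ and refine the partition. The terms in $\cJ$ cancel in the limit, and Gronwall's lemma gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The function $t\mapsto\cI(w(t),v(t))$ is Lipschitz. Since $\eta\in C^1$, its derivative is almost everywhere the sum of the two derivatives estimated in Lemmas \ref{lem:aux} and \ref{lem:scheme}. In this sum the terms in $\cJ$ cancel, and by \eqref{eq:choice} so do the terms in $\cN$. Gronwall's lemma gives
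\[
\cI(w(t),v(t))\lesssim\cI(\bar u_0,v_0)+Mh^{1/2}+M^2h/\delta .
\]
Next, $|u(x)-w(x)|\le|u(x)-V|+|w(x)-V|$ and $\int_Y\rho(x-y)\,d\mu\gtrsim1$. Together with Lemma \ref{lem:exact}, this yields
\begin{align*}
\norm{u(t)-w(t)}_{L^1}&\lesssim\cI(u(t),v(t))+\cI(w(t),v(t))\\
&\lesssim\cI(u_0,v_0)+\cI(\bar u_0,v_0)+Mh^{1/2}+M^2h/\delta .
\end{align*}
Since $\rho(x-y)\sim\rho(x'-y)$ for $x$ and $x'$ in the same element, Jensen's inequality gives $\cI(\bar u_0,v_0)\lesssim\cI(u_0,v_0)$. Moreover,
\[
\cI(u_0,v_0)\lesssim\omega_\eps(u_0)+\norm{u_0-v_0}_{L^1}+\delta .
\]
No constant depends on $v_0$ or $\delta$, so we may let $v_0\to u_0$ in $L^1(\Gamma)$. If $M=0$ we let $\delta\to0$, and otherwise we take $\delta=\min(1,M)\,h^{1/2}$. Since $\norm{u_h-w}_{L^1}\lesssim Mh$, the first estimate follows. The second follows from Lemma \ref{lem:geo}(b).
\end{proof}

\begin{remark}
For $k=0$ the proof also applies to $\Gamma=\R^d$, with $F=F(\xi)$, $u_0\in L^\infty(\R^d)$ and a shape-regular simplicial mesh with $\inf_Kh_K>0$. Take the coordinate vectors as $X_i$, and multiply $d\mu$ by the weight $\varpi(y)=(1+|y-y_0|^2)^{-(d+1)/2}$. Since $|D\varpi|+|D^2\varpi|\lesssim\varpi$, the derivatives and differences of $\varpi$ add only terms $O(\cI)$ in Lemmas \ref{lem:aux} and \ref{lem:scheme}. Integrating the resulting weighted estimate over $y_0\in\R^d$ gives $\norm{u(t)-u_h(t)}_{L^1(\R^d)}\lesssim h^{1/2}|u_0|_{BV}$.
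\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
For $z\in S_{h0}$ set
\[
(Ez)_K=z_K-\frac\tau{|K|}\sum_{e\subset\partial K}|e|\,H_{K,e}(z_K,z_{K'}).
\]
Under the CFL condition, $E$ preserves order, constants and integrals. It therefore does not increase the maximum norm, and it is nonexpansive in $L^1$ \cite{CT}. The semi-discrete solution with $k=0$ satisfies $w'=(Ew-w)/\tau$.

The nonlinear Chernoff estimate (\cite{MO}, \cite[Chapter I]{Br}) states that, for a nonexpansive map $E$ of a Banach space, the solution of this differential equation satisfies
\[
\norm{w(n\tau)-E^nw(0)}\le\sqrt n\,\norm{Ew(0)-w(0)} .
\]
By \eqref{eq:const} and the $L^1$ trace and Poincar\'e inequalities on each element,
\[
\norm{E\bar u_0-\bar u_0}_{L^1}\le\tau L\sum_{K,e}|e|\,|\bar u_{0,K}-\bar u_{0,K'}|\lesssim\tau\,|u_0|_{BV}.
\]
Since $n\tau\le T$ and $\tau\lesssim h$, we obtain $\norm{w(n\tau)-E^n\bar u_0}_{L^1}\lesssim h^{1/2}|u_0|_{BV}$.

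We treat the geometric error as a perturbation, as in \cite{GM}. By \eqref{eq:geo} and \eqref{eq:mesh},
\[
\norm{U^{n+1}-EU^n}_{L^\infty}\lesssim\tau h\big(1+\norm{U^n}_{L^\infty}\big).
\]
The discrete Gronwall lemma gives $\norm{U^n}_{L^\infty}\lesssim1+\norm{u_0}_{L^\infty}$. As $E$ is nonexpansive, it follows that $\norm{U^n-E^n\bar u_0}_{L^1}\lesssim h(1+\norm{u_0}_{L^\infty})$. Theorem \ref{thm:main} with $k=0$ and the triangle inequality complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
This is the usual energy argument for DG methods (cf.\ \cite{ZS}), with the limiter supplying the pointwise control of $u_h$. Constants may now depend on $u$ and $M$, and $\norm\cdot$ is the norm of $L^2(\Gamma)$.

Let $\Pi$ be the $L^2$ projection onto $S_{hk}$. It is elementwise stable in $L^\infty$ and preserves constants and means. Hence $|\Pi u-\bar u_K|\le C_\Pi h_K\norm{\nabla_\Gamma u}_{L^\infty}$ on $K$, so that $\Pi u\in\Ch$ and $u_h(0)=\Pi u_0$. Put
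\[
\zeta=u_h-\Pi u,\qquad\theta=u-\Pi u,\qquad\psi=u_h-u=\zeta-\theta .
\]
Standard approximation estimates give
\[
\norm\theta\lesssim h^{k+1},\qquad\sum_K\norm{\nabla_\Gamma\theta}_{L^2(K)}^2\lesssim h^{2k},\qquad\sum_K\norm\theta_{L^2(\partial K)}^2\lesssim h^{2k+1}.
\]
We take $z=\Pi u$ in \eqref{eq:dg} and subtract the identity $(\partial_tu,\zeta)+\mathcal B(u;\zeta)=0$. Since $(\partial_t\theta,\zeta)=0$,
\begin{equation}\label{eq:energy}
\frac12\frac d{dt}\norm\zeta^2+\big[\mathcal B(u_h;\psi)-\mathcal B(u;\psi)\big]+\big[\mathcal B(u_h;\theta)-\mathcal B(u;\theta)\big]\le0 .
\end{equation}

For the first bracket, let $\Psi=\int_u^{u_h}\big(F(x,s)-F(x,u)\big)ds$. By \eqref{eq:F}, on each element
\[
\big(F(x,u_h)-F(x,u)\big)\cdot\nabla_\Gamma\psi=\divG\Psi+O(\psi^2).
\]
After the divergence theorem, the terms on a face with traces $a=u_h|_K$ and $b=u_h|_{K'}$ combine to
\[
\int_e\int_b^a\big(\widehat H_{K,e}(x,a,b)-F(x,s)\cdot n_K\big)\,ds\ge\gamma\int_e(a-b)^2 .
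\]
Writing $J^2=\sum_e\int_e(a-b)^2$, we see that the first bracket is at least $\gamma J^2-C\norm\psi^2$.

After an integration by parts, the second bracket equals
\[
\sum_K\int_K\divG\big(F(x,u_h)-F(x,u)\big)\,\theta+\sum_{K,e}\int_e\big(\widehat H_{K,e}(x,a,b)-F(x,a)\cdot n_K\big)\,\theta|_K .
\]
The face terms are $O(Jh^{k+1/2})$. With $g=\partial_\xi F(x,u_h)$, the divergence equals $g\cdot\nabla_\Gamma\zeta-g\cdot\nabla_\Gamma\theta+O(|\psi|)$. The last two terms contribute $O(h^{2k+1}+\norm\psi\norm\theta)$.

Since $u_h\in\Ch$, the field $g$ varies by $O(h_K)$ on $K$. There is therefore a field $g_K$ on $K$, the push-forward of a constant vector under $G_K$, with $|g-g_K|\lesssim h_K$. The function $g_K\cdot\nabla_\Gamma\zeta$ lies in $S_{hk}|_K$ and is orthogonal to $\theta$. By an inverse inequality, the term $g\cdot\nabla_\Gamma\zeta$ thus contributes $O(\norm\zeta\norm\theta)$.

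Inserting these bounds into \eqref{eq:energy} and using Young's inequality, we obtain $\frac d{dt}\norm\zeta^2\lesssim\norm\zeta^2+h^{2k+1}$. Since $\zeta(0)=0$, Gronwall's lemma concludes the proof.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:geo}}

(a) The bounds on the derivatives follow by differentiation. The comparison follows from $\eps^2+|z+z'|^2\sim\eps^2+|z|^2$. For $x\in\Gamma$ and $r\le\operatorname{diam}\Gamma$, the set $\{y\in\Gamma:|x-y|\le r\}$ has measure $\sim r^d$. Moreover, $\rho(z)\sim\eps^{-d}$ for $|z|\le\eps$, and $\rho(z)\sim\eps^{-d}2^{-j(d+2)}$ for $|z|\sim2^j\eps$, $j\ge0$. Summing over $j$ gives $\int_\Gamma\rho(x-y)\,dy\sim1$.

(b) For every $r>0$,
\[
\iint_{|x-y|\le r}|z(x)-z(y)|\,dy\,dx\lesssim r^{d+1}|z|_{BV}.
\]
For small $r$ this follows in finitely many charts from the bound on $L^1$ translates of a $BV$ function. For the other values of $r$ it is the Poincar\'e inequality on $\Gamma$. Hence
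\[
\omega_\eps(z)\lesssim\sum_{j\ge0}\eps^{-d}2^{-j(d+2)}(2^j\eps)^{d+1}|z|_{BV}\lesssim\eps|z|_{BV}.
\]

(c) For $d=1$ take the unit tangent. For $d\ge2$, consider a chart with volume density $\sqrt g$. The fields
\[
\frac1{\sqrt g}\big(\partial_j\chi\,\partial_i-\partial_i\chi\,\partial_j\big),\qquad i\ne j,
\]
with $\chi$ smooth and compactly supported in the chart, are divergence free. They span the tangent space at any given point of the chart. By compactness, finitely many such fields span every tangent space, with uniformly bounded coefficients.

(d) The flow of a divergence free field preserves the measure. Since $|\Phi_i^{\pm1}y-y|\lesssim\ell\le\eps$, the comparison follows from (a). Also by (a), the second derivative of $\rho(x-\cdot)$ along the flow line through $y$ is $O(\eps^{-2})\rho(x-y)$ for times of modulus at most $\ell$. Taylor's formula therefore gives \eqref{eq:flow} with $X_i(y)$ in place of $X_i(x)$. Finally, $|X_i(x)-X_i(y)|\,|\nabla\rho(x-y)|\lesssim\rho(x-y)$ and $\ell\le\ell^2/h$, so the replacement is absorbed in the remainder. \qed

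\end{document}
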